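\documentclass[12pt]{amsart}
\usepackage{amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{definition}{Definition}[section]
\numberwithin{equation}{section}
\newcommand{\R}{{\mathbb R}}
\newcommand{\C}{{\mathbb C}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\Sb}{\overline{\Sigma}}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Non-holomorphic stable minimal surfaces]
{Non-holomorphic stable minimal surfaces of genus one and of codimension three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We construct a complete embedded stable minimal surface of genus one and finite total curvature in $\R^7$ which is not holomorphic. This answers a question of Fraser and Schoen. Such surfaces exist in every positive genus, and they exist in $\R^5$ if branch points are allowed. We also construct closed immersed non-holomorphic stable minimal surfaces in flat tori of dimensions five and six.
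\end{abstract}
\maketitle

{\bf Mathematics Subject Classification (2020):} 53A10 (primary), 53C42, 30F30 (secondary).

\section{Introduction}

Let $\Sigma$ be a connected Riemann surface and let $X$ be a conformal minimal immersion of $\Sigma$, possibly with branch points, into $\R^n$ or into a flat torus $\R^n/\Gamma$. The normal bundle extends smoothly over the branch points. One calls $X$ {\bf stable} if
\begin{equation}\label{e-stable}
\int_\Sigma\left(|(\nabla V)^\perp|^2-|(\nabla V)^\top|^2\right)dA\geq 0
\end{equation}
for every compactly supported normal vector field $V$.

By Wirtinger's inequality, complex curves minimize area and are therefore stable. The Bernstein problem for surfaces of higher codimension asks when there are no other complete stable examples.

\begin{definition}
We say that $X:\Sigma\to\R^n$ is {\bf holomorphic} if its image lies in an even dimensional affine subspace and $X$ is holomorphic for a constant orthogonal complex structure on that subspace. We say that $X$ is {\bf full} if its image lies in no hyperplane. For a map into a torus, both terms refer to the lift to the universal covers.
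\end{definition}

Complete oriented stable minimal surfaces immersed in $\R^3$ are planes, by the work of do Carmo-Peng, Fischer-Colbrie-Schoen and Pogorelov (\cite{dCP,FCS,Po}). In higher codimension there are two basic theorems, both due to Micallef. The first says that a complete oriented parabolic stable minimal surface in $\R^4$ is holomorphic (\cite{Mi1}). It remains true in the presence of branch points (\cite{Mi2}), and it also holds for closed surfaces in flat four dimensional tori (\cite{Mi1,Mi3}). The second says that a complete oriented stable minimal surface of genus zero and finite total curvature in $\R^n$ is holomorphic, for every $n$ (\cite{Mi1}). Sagman-Thalmaier recently extended the second theorem to a class of genus zero surfaces of infinite total curvature (\cite{ST}).

In the opposite direction, Arezzo-Micallef found non-holomorphic stable surfaces in flat tori of high dimension (\cite{AM}), and Arezzo-Micallef-Pirola found examples of genus two and finite total curvature in Euclidean spaces of high dimension (\cite{AMP}). This left two cases undecided. One is genus one. Fraser-Schoen proved that a complete oriented surface of genus one and finite total curvature is holomorphic if all of its finite covers are stable, and they left open whether stability alone is enough (\cite[Section 1]{FS}). Li-Wang have extended their theorem to complete parabolic surfaces of any genus, again assuming that all finite covers are stable (\cite{LW}). The other case is low codimension. To our knowledge, no non-holomorphic stable surface was known in a flat torus of dimension five or six, or with finite total curvature in $\R^5$ or $\R^6$.

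\vspace{.1in}

We prove the following theorem.

\begin{theorem}\label{maintheorem}
Let $p$ be a monic polynomial of degree $2g+1\geq3$ with simple roots, and let
$$\Sigma=\{(u,s)\in\C^2\ |\ s^2=p(u)\},$$
a Riemann surface of genus $g$ with one end. For every $n\geq5$ there is a proper branched conformal minimal immersion $X:\Sigma\to\R^n$ such that
\begin{enumerate}
\item $X$ is complete and has finite total curvature,
\item $X$ is stable,
\item $X$ is full and is not holomorphic,
\item if $n\geq7$, then $X$ is an embedding without branch points.
\end{enumerate}
\end{theorem}

The case $g=1$ answers the question of Fraser and Schoen.

\begin{corollary}\label{cor-genus-one}
Every once punctured torus has a conformal embedding into $\R^7$ as a complete stable minimal surface of finite total curvature which is not holomorphic.
\end{corollary}

For branched surfaces, the two theorems of Micallef turn out to cover all the cases in which rigidity holds.

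\begin{corollary}\label{cor-table}
Let $g\geq0$ and $n\geq3$. All complete oriented stable branched minimal surfaces of genus $g$ and finite total curvature in $\R^n$ are holomorphic if and only if $g=0$ or $n\leq4$.
\end{corollary}

\begin{remark}
Throughout the paper, a branched surface has finitely many branch points. Our examples in $\R^5$ and $\R^6$ do have branch points, and we do not know whether there are unbranched examples of finite total curvature in these two spaces.
\end{remark}

Thus the theorem of Fraser and Schoen needs a hypothesis on covers. We show that a single double cover is enough.

\begin{theorem}\label{thm-cover}
Let $X:\Sigma\to\R^n$ be a complete branched minimal surface of genus one and finite total curvature, and let $\Sb$ be the torus obtained by filling in the ends. If the lift of $X$ to one connected unramified finite cover of $\Sb$ of degree at least two is stable, then $X$ is holomorphic.
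\end{theorem}

In flat tori we reach dimension five without branch points.

\begin{theorem}\label{thm-tori}
For each $n\in\{5,6,7,8\}$ there is a full stable minimal immersion of a closed oriented surface of genus four into a rectangular flat torus $\R^n/\Gamma$ which is not holomorphic.
\end{theorem}

The dimension five is the least possible by Micallef's first theorem. The genus four is also the least possible (Remark \ref{rmk-genus}).

\vspace{.1in}

Our examples resemble the ends in the work of Han-Li-Sun-Zhou on translating solitons in $\R^4$ with finite total curvature (\cite{HLSZ}). They attach to each end a constant complex structure for which the K\"ahler angle decays. The end is then almost a complex curve, and the error in a flux integral is small because the angle is small. Here we write down a family $X_\lambda$ in $\R^5$ whose K\"ahler angle is $O(\lambda^{-1})$ and decays along the end. Its second variation is bounded below by the sum of two terms. One is a nonnegative period term, which is also present for complex curves. The other is an error which vanishes exactly for complex curves. A small angle does not by itself make the error small compared with the period term. The main step, Theorem \ref{thm-key}, gives an algebraic condition under which their ratio is $O(\lambda^{-1})$ as well. No theorem of \cite{HLSZ} is needed in the proofs.

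Several ideas are borrowed. Studying stability through variations of the conformal structure is the method of \cite{AM,AMP,EM}, and variations built from Beltrami differentials are used in \cite{MS,ST}. Proposition \ref{prop-criterion} is a version of this method. Our error term is the product of a quadric with the Schiffer kernel. Such products appear in the work of Colombo-Frediani-Ghigi on the second fundamental form of the Torelli map (\cite{CFG}). On the first three coordinates, the parameter $\lambda$ acts as the L\'opez-Ros deformation (\cite{LR}).

\vspace{.1in}

Section 2 contains the stability criterion and the proof of Theorem \ref{thm-cover}. In Section 3 we estimate the K\"ahler angle and the second variation of $X_\lambda$. Theorem \ref{maintheorem} is proved in Section 4, and the examples in flat tori are given in Section 5.

\vspace{.2in}

\section{Preliminaries}

From now on $\Sb$ is a compact connected Riemann surface of genus $g$, and $\Sigma\subset\Sb$ is the complement of a finite, possibly empty, set. We consider maps
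\begin{equation}\label{e-weier}
X=\re\int\Phi,\qquad \Phi=(\Phi_1,\dots,\Phi_n)\not\equiv0,\qquad \Phi\cdot\Phi=0,
\end{equation}
where the $\Phi_k$ are meromorphic $1$-forms on $\Sb$ which are holomorphic on $\Sigma$. The dot denotes the complex bilinear product. The real parts of the periods are required to vanish, or to lie in $\Gamma$ if the target is $\R^n/\Gamma$. Such a map is a branched conformal minimal immersion, and its branch points are the zeros of $\Phi$. If $\Phi$ has a pole at each point of $\Sb\setminus\Sigma$, then $X$ is complete and has finite total curvature. Conversely, every complete oriented minimal surface of finite total curvature in $\R^n$ has this form (\cite{CO}).

Let $\Sigma^\circ\subset\Sigma$ be the complement of the branch points. In a local coordinate $z=x+iy$ we write $\Phi=\phi\,dz$. Integrals with no measure indicated are taken over $\Sb$ with respect to $dx\,dy$, and in them $|\nabla V|^2=|V_x|^2+|V_y|^2$. All of them are independent of the coordinate. For $V\in C^\infty(\Sb,\R^n)$ set
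\begin{equation}\label{e-Q}
Q(V)=\int\left(|\nabla V|^2-8\frac{|V_z\cdot\phi|^2}{|\phi|^2}\right).
\end{equation}

\begin{lemma}\label{lem-Q}
The following are equivalent:
\begin{enumerate}
\item $X$ is stable,
\item $Q(V)\geq0$ for all $V\in C_c^\infty(\Sigma^\circ,\R^n)$,
\item $Q(V)\geq0$ for all $V\in C^\infty(\Sb,\R^n)$.
\end{enumerate}
\end{lemma}

\begin{proof}
On $\Sigma^\circ$ let $e_1,e_2$ be the unit vectors along $X_x,X_y$, and let $T_{ij}=\langle\nabla_{e_i}V,e_j\rangle$. We have $\phi=X_x-iX_y$ and $dA=\frac12|\phi|^2dx\,dy$. Hence
\begin{align*}
8\frac{|V_z\cdot\phi|^2}{|\phi|^2}\,dx\,dy&=\left((T_{11}-T_{22})^2+(T_{12}+T_{21})^2\right)dA\\
&=\left(|T|^2-2\det T\right)dA,
\end{align*}
and so
$$Q(V)=\int_\Sigma\left(|(\nabla V)^\perp|^2+2\det T\right)dA.$$
If $V$ is normal, then $T$ is symmetric and trace free, and $Q(V)$ is the left hand side of \eqref{e-stable}. Thus (3) implies (1).

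For $V\in C_c^\infty(\Sigma^\circ,\R^n)$ the last integral is the second derivative of the area of $X+tV$ at $t=0$. Since $X$ is minimal, it depends only on $V^\perp$. Thus (1) implies (2).

Finally, $|Q(V)|\leq\int|\nabla V|^2$, so $Q$ is continuous in the Dirichlet norm. The set $\Sb\setminus\Sigma^\circ$ is finite. Logarithmic cutoff functions therefore approximate any $V\in C^\infty(\Sb,\R^n)$ in this norm by fields with compact support in $\Sigma^\circ$. Thus (2) implies (3).
\end{proof}

The failure of $X$ to be holomorphic is recorded by the symmetric bidifferential
\begin{equation}\label{e-q}
q(z,w)=\Phi(z)\cdot\Phi(w)\qquad\text{on }\Sigma\times\Sigma .
\end{equation}

\begin{lemma}\label{lem-hol}
$X$ is holomorphic if and only if $q\equiv0$.
\end{lemma}

\begin{proof}
Let $E\subset\C^n$ be the span of the values of $\phi$. Then $q\equiv0$ means that $E$ is isotropic. If $X$ is holomorphic for an orthogonal complex structure $J$, then $E$ lies in the $i$-eigenspace of $J$, which is isotropic. Conversely, if $E$ is isotropic, then $E$ and $\bar E$ are orthogonal for the Hermitian product. Setting $J=i$ on $E$ and $J=-i$ on $\bar E$ defines an orthogonal complex structure on $(E\oplus\bar E)\cap\R^n$. The differential of $X$ takes values in this space, and $JX_x=X_y$.
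\end{proof}

Next we recall the Schiffer kernel (\cite{SS}). Fix a smooth area form $d\nu$ on $\Sb$ of total area one. Its Green function $G(z,w)$ is symmetric and smooth off the diagonal. We normalize it so that $G-\log|z-w|^2$ is smooth near the diagonal and
$$G_{z\bar z}\,dx\,dy=\pi(\delta_w-d\nu).$$
The {\bf Schiffer kernel} is $L=G_{zw}\,dz\,dw$. It is symmetric and holomorphic off the diagonal, and near the diagonal
\begin{equation}\label{e-L}
L=\left(\frac1{(z-w)^2}+\text{a holomorphic function}\right)dz\,dw.
\end{equation}
If $G'$ is the Green function of another area form, then $(G'-G)_w$ is harmonic in $z$, hence independent of $z$. So $L$ does not depend on $d\nu$. In particular,
\begin{equation}\label{e-L-inv}
(\sigma\times\sigma)^*L=L\qquad\text{for every automorphism $\sigma$ of }\Sb .
\end{equation}

Since $q$ is symmetric and vanishes on the diagonal, it vanishes there to second order. Therefore $Lq$ is holomorphic on all of $\Sigma\times\Sigma$. It is a quadratic differential in each variable.

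Let $\mathcal K$ be the space of holomorphic $1$-forms on $\Sb$, with the norm $\|h\,dz\|^2=\int|h|^2$, and let $\omega_1,\dots,\omega_g$ be an orthonormal basis. Let $\mathcal B$ be the space of smooth Beltrami differentials $\mu\,d\bar z/dz$ with compact support in $\Sigma^\circ$. Using the same letter for a differential and for its local coefficient, we write $\langle\mu,\Omega\rangle=\int\mu\,\Omega$ for a quadratic differential $\Omega$. For $\mu\in\mathcal B$ define $N(\mu)\geq0$ and $M(\mu)\in\C$ by
\begin{align}
N(\mu)^2&=\sum_{j=1}^g\sum_{k=1}^n|\langle\mu,\omega_j\Phi_k\rangle|^2,\label{e-N}\\
M(\mu)&=\iint L(z,w)\,q(z,w)\,\mu(z)\,\mu(w).\label{e-M}
\end{align}
These are the period term and the error term mentioned in the introduction.

\begin{proposition}\label{prop-criterion}
$X$ is stable if and only if
\begin{equation}\label{e-criterion}
|M(\mu)|\leq\pi N(\mu)^2\qquad\text{for all }\mu\in\mathcal B.
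\end{equation}
\end{proposition}

\begin{proof}
Fix $\mu\in\mathcal B$ and put $b=\mu\phi$, so that $b\,d\bar z$ is a smooth $\C^n$-valued form on $\Sb$. Define
$$f(z)=\frac1\pi\int G(z,w)\,b_w(w)=-\frac1\pi\int G_w(z,w)\,b(w),\qquad U=\re f .$$
Since $\int b_z=0$, the function $f$ is a smooth solution of $f_{z\bar z}=b_z$. Hence $h=b-f_{\bar z}$ is the coefficient of an antiholomorphic form. By Stokes' theorem, $\bar\partial f$ is orthogonal to all antiholomorphic forms. So $h\,d\bar z$ is the orthogonal projection of $b\,d\bar z$ onto the span of $\bar\omega_1,\dots,\bar\omega_g$, taken componentwise. This gives
\begin{equation}\label{e-1}
\int b\cdot\overline{f_{\bar z}}=\int|b|^2-\int|h|^2=\int|b|^2-N(\mu)^2 .
\end{equation}

Near the diagonal, $-G_w$ differs from $1/(z-w)$ by a smooth function. The formula for the derivative of a Cauchy transform then yields
$$f_z(z)=-\frac1\pi\,{\rm p.v.}\!\int L(z,w)\,b(w).$$
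Taking the dot product with $b(z)$ turns the kernel into $Lq$, which has no singularity. Thus
\begin{equation}\label{e-2}
\int b\cdot f_z=-\frac1\pi M(\mu).
\end{equation}

Let $V\in C^\infty(\Sb,\R^n)$. Stokes' theorem gives $\int h\cdot V_z=0$ and $\int f_{\bar z}\cdot V_z=\frac14\int\nabla f\cdot\nabla V$. Therefore
\begin{equation}\label{e-3}
4\re\int b\cdot V_z=\int\nabla U\cdot\nabla V .
\end{equation}
We take $V=U$ and use $2U_z=f_z+\overline{f_{\bar z}}$. By \eqref{e-1} and \eqref{e-2},
\begin{equation}\label{e-4}
\int|\nabla U|^2=2\int|b|^2-2N(\mu)^2-\frac2\pi\re M(\mu).
\end{equation}

For general $V$, consider the Beltrami differential $\mu_V=2\,\overline{V_z\cdot\phi}/|\phi|^2$ on $\Sigma^\circ$. Pointwise,
$$2|\phi|^2|\mu-\mu_V|^2=2|b|^2-8\re(b\cdot V_z)+8\frac{|V_z\cdot\phi|^2}{|\phi|^2}.$$
We integrate this, add \eqref{e-Q}, and apply \eqref{e-3} and \eqref{e-4}. The result is
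\begin{equation}\label{e-identity}
\begin{split}
Q(V)&+2\int|\phi|^2|\mu-\mu_V|^2\\
&=\int|\nabla(V-U)|^2+2N(\mu)^2+\frac2\pi\re M(\mu).
\end{split}
\end{equation}

Assume \eqref{e-criterion}. If $V\in C_c^\infty(\Sigma^\circ,\R^n)$, then $\mu_V\in\mathcal B$, and \eqref{e-identity} with $\mu=\mu_V$ gives $Q(V)\geq0$. So $X$ is stable by Lemma \ref{lem-Q}.

Conversely, assume that $X$ is stable. Then $Q(U)\geq0$ by Lemma \ref{lem-Q}, and \eqref{e-identity} with $V=U$ gives $-\re M(\mu)\leq\pi N(\mu)^2$. Replacing $\mu$ by $e^{it}\mu$ multiplies $M$ by $e^{2it}$ and leaves $N$ unchanged. This proves \eqref{e-criterion}.
\end{proof}

The criterion allows us to enlarge the target without losing stability.

\begin{corollary}\label{cor-enlarge}
Suppose that $X$ is stable and not holomorphic. Let $\hat\Phi$ be obtained from $\Phi$ by one of the following operations:
\begin{enumerate}
\item[(a)] replace a component $\Phi_k$ by the two components $\sqrt2\,\Phi_k$ and $i\Phi_k$;
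\item[(b)] append the two components $dH$ and $-i\,dH$, where $H$ is meromorphic on $\Sb$ and holomorphic on $\Sigma$.
\end{enumerate}
If $\hat\Phi$ satisfies the period condition, then $\hat X=\re\int\hat\Phi$ is stable and not holomorphic.
\end{corollary}

\begin{proof}
Neither operation changes $q$, creates a branch point, or decreases $N$. Both sides of \eqref{e-criterion} are continuous under bounded pointwise convergence of $\mu$ on a fixed compact subset of $\Sigma$. So \eqref{e-criterion} for $X$ also holds when the support of $\mu$ meets the branch points of $X$. The claim now follows from Proposition \ref{prop-criterion} and Lemma \ref{lem-hol}.
\end{proof}

The converse direction of the criterion gives the result on covers.

\begin{proof}[Proof of Theorem \ref{thm-cover}]
We work on the covering torus $\C/\Lambda$ with its flat coordinate $z$. There is a deck translation $\tau\notin\Lambda$, and $\phi(z+\tau)=\phi(z)$. By \eqref{e-L}, we have $L=(\wp(z-w)+c)\,dz\,dw$ for a constant $c$, where $\wp$ is the Weierstrass function of $\Lambda$.

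Given $\mu_0\in\mathcal B$, put $\mu(z)=\mu_0(z)-\mu_0(z-\tau)$. Then $\int\mu\phi=0$. Since $\mathcal K=\C\,dz$, this says that $N(\mu)=0$. Proposition \ref{prop-criterion} gives
$$0=M(\mu)=\iint P(z-w)\,q(z,w)\,\mu_0(z)\,\mu_0(w),$$
where $P(\xi)=2\wp(\xi)-\wp(\xi+\tau)-\wp(\xi-\tau)$. The kernel $P(z-w)q(z,w)$ is symmetric and holomorphic away from the punctures. As $\mu_0$ is arbitrary, polarization shows that this kernel vanishes. But $P$ has a pole at $0$, so $P\not\equiv0$. Hence $q\equiv0$, and $X$ is holomorphic by Lemma \ref{lem-hol}.
\end{proof}

\vspace{.2in}

\section{The estimates for the K\"ahler angle and the second variation}

\subsection{A family of almost holomorphic surfaces}

Let $u$ and $\psi$ be meromorphic functions on $\Sb$, with $u$ not constant, and let $\eta\not\equiv0$ be a meromorphic $1$-form. Assume that $\eta$, $u\eta$, $u^2\eta$ and $\psi\eta$ are holomorphic on $\Sigma$. For $\lambda\geq1$ define
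\begin{equation}\label{e-family}
\Phi^\lambda=\left(\frac{\lambda u^2-\lambda^{-1}}2,\ \frac{\lambda u^2+\lambda^{-1}}{2i},\ u,\ \frac{\lambda^2\psi}2,\ \frac{\lambda^2\psi}{2i}\right)\eta .
\end{equation}
On $\Sigma\times\Sigma$ we mark by a tilde the quantities evaluated at the second point. A direct computation gives
\begin{equation}\label{e-q-family}
q=-\frac12(u-\tilde u)^2\,\eta\,\tilde\eta .
\end{equation}
In particular $\Phi^\lambda\cdot\Phi^\lambda=0$, and $q$ is nonzero and independent of $\lambda$. So whenever the period condition holds, $X_\lambda=\re\int\Phi^\lambda$ is a branched minimal immersion which is not holomorphic. Its coordinates are given by
\begin{equation}\label{e-coordinates}
\begin{gathered}
x_1+ix_2=\frac\lambda2\int u^2\eta-\frac1{2\lambda}\overline{\int\eta},\qquad x_3=\re\int u\eta,\\
x_4+ix_5=\frac{\lambda^2}2\int\psi\eta ,
\end{gathered}
\end{equation}
where the integrals are primitives.

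These formulas single out the complex structure on the hyperplane $\{x_3=0\}$ with K\"ahler form $dx_1\wedge dx_2+dx_4\wedge dx_5$. As in \cite{CW}, the K\"ahler angle $\alpha$ is defined by
$$X_\lambda^*(dx_1\wedge dx_2+dx_4\wedge dx_5)=\cos\alpha\,dA .$$

\begin{proposition}\label{prop-angle}
If $u$ and $\psi$ have no common zero on $\Sb$, then there is a constant $C$, independent of $\lambda$, such that
\begin{equation}\label{e-angle}
\sin^2\frac\alpha2\leq\frac{C}{\lambda^2(1+|u|^2)} .
\end{equation}
\end{proposition}

\begin{proof}
By \eqref{e-family} and \eqref{e-coordinates},
\begin{align*}
dA&=\tfrac14\left(\lambda^4|\psi|^2+\lambda^2|u|^4+2|u|^2+\lambda^{-2}\right)|\eta|^2dx\,dy,\\
\cos\alpha\,dA&=\tfrac14\left(\lambda^4|\psi|^2+\lambda^2|u|^4-\lambda^{-2}\right)|\eta|^2dx\,dy .
\end{align*}
Hence
$$\sin^2\frac\alpha2=\frac{|u|^2+\lambda^{-2}}{\lambda^4|\psi|^2+\lambda^2|u|^4+2|u|^2+\lambda^{-2}}\leq\frac{1+|u|^2}{\lambda^2(|\psi|^2+|u|^4)} .$$
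By assumption, $|\psi|$ has a positive lower bound where $|u|$ is small. So $|\psi|^2+|u|^4\geq c(1+|u|^2)^2$ on $\Sb$ for some $c>0$.
\end{proof}

\subsection{Estimate of the error term}

The four forms $\eta,u\eta,u^2\eta,\psi\eta$ enter \eqref{e-coordinates} with the weights $\lambda^{-1},1,\lambda,\lambda^2$. The last two give the complex linear part of $dX_\lambda$, and the first two produce the K\"ahler angle. We index four spaces of quadratic differentials by the same exponents:
\begin{equation}\label{e-W}
W_{-1}=\eta\,\mathcal K,\qquad W_0=u\eta\,\mathcal K,\qquad W_1=u^2\eta\,\mathcal K,\qquad W_2=\psi\eta\,\mathcal K .
\end{equation}

\begin{definition}
The triple $(u,\psi,\eta)$ is {\bf admissible} if, with $q$ given by \eqref{e-q-family},
$$Lq\in\sum_{j+k\geq1}W_j\otimes W_k .$$
\end{definition}

\begin{theorem}\label{thm-key}
Let $(u,\psi,\eta)$ be admissible, and let $N_\lambda$ be the period term of $\Phi^\lambda$. Then there is a constant $C$ such that
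\begin{equation}\label{e-key}
|M(\mu)|\leq\frac C\lambda\,N_\lambda(\mu)^2\qquad\text{for all }\mu\in\mathcal B\text{ and }\lambda\geq1 .
\end{equation}
Consequently, $X_\lambda$ is stable and not holomorphic for every sufficiently large $\lambda$ for which the period condition holds.
\end{theorem}

\begin{proof}
Neither $\mathcal B$ nor $M$ depends on $\lambda$. By \eqref{e-family} and the parallelogram law,
\begin{equation}\label{e-N-family}
\begin{split}
N_\lambda(\mu)^2=\sum_{l=1}^g\Big(&\frac1{2\lambda^2}|\langle\mu,\eta\,\omega_l\rangle|^2+|\langle\mu,u\eta\,\omega_l\rangle|^2\\
&+\frac{\lambda^2}2|\langle\mu,u^2\eta\,\omega_l\rangle|^2+\frac{\lambda^4}2|\langle\mu,\psi\eta\,\omega_l\rangle|^2\Big).
\end{split}
\end{equation}
By the Cauchy-Schwarz inequality, each $\Omega\in W_j$ satisfies
$$|\langle\mu,\Omega\rangle|\leq C_\Omega\,\lambda^{-j}N_\lambda(\mu),$$
with $C_\Omega$ independent of $\mu$ and $\lambda$. By admissibility, $Lq$ is a finite sum of terms $\Omega\otimes\Omega'$ with $\Omega\in W_j$, $\Omega'\in W_k$ and $j+k\geq1$. Such a term contributes $\langle\mu,\Omega\rangle\langle\mu,\Omega'\rangle$ to $M(\mu)$, and
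$$|\langle\mu,\Omega\rangle\langle\mu,\Omega'\rangle|\leq C_\Omega C_{\Omega'}\,\lambda^{-1}N_\lambda(\mu)^2 .$$
Summing gives \eqref{e-key}. The last assertion follows from Proposition \ref{prop-criterion} and Lemma \ref{lem-hol}.
\end{proof}

\vspace{.2in}

\section{Proof of Theorem \ref{maintheorem}}

In this section $\Sigma=\{s^2=p(u)\}$ is the curve of Theorem \ref{maintheorem}, and $\Sb=\Sigma\cup\{\infty\}$. We use the following standard facts. The functions $u$ and $s$ have poles of orders $2$ and $2g+1$ at $\infty$. Every meromorphic function with no other pole has the form $A(u)+sB(u)$, with $A$ and $B$ polynomials. The form $\theta=du/s$ has divisor $(2g-2)\infty$, and
$$\mathcal K={\rm span}\{\theta,u\theta,\dots,u^{g-1}\theta\}.$$

To find an admissible triple, we first write the Schiffer kernel in the classical form due to Klein (see \cite{Ba}).

\begin{lemma}\label{lem-klein}
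There is a symmetric polynomial $R(u,\tilde u)$, of degree at most $g+1$ in each variable, such that $R(u,u)=p(u)$ and
\begin{equation}\label{e-klein}
2(u-\tilde u)^2L=\left(s\tilde s+R(u,\tilde u)\right)\theta\,\tilde\theta .
\end{equation}
\end{lemma}

\begin{proof}
The function $K=2(u-\tilde u)^2L/(\theta\tilde\theta)$ is symmetric and holomorphic on $\Sigma\times\Sigma$. If the second point is fixed, it has a pole of order at most $4+(2g-2)=2g+2$ at $\infty$. It therefore lies in $S={\rm span}\{1,u,\dots,u^{g+1},s\}$. By symmetry, $K\in S\otimes S$.

By \eqref{e-L-inv}, $K$ is unchanged when $s$ and $\tilde s$ both change sign. Hence $K=c\,s\tilde s+R(u,\tilde u)$, with a constant $c$ and a symmetric polynomial $R$ of the stated degree. On the diagonal, \eqref{e-L} gives $K=2(du/\theta)^2=2p(u)$. At a pair of distinct points $(u,s)$ and $(u,-s)$ we have $K=0$. So
$$cp(u)+R(u,u)=2p(u),\qquad -cp(u)+R(u,u)=0 .$$
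It follows that $c=1$ and $R(u,u)=p(u)$.
\end{proof}

The family \eqref{e-family} depends on the position of the origin in the $u$-plane. The next lemma finds the right position.

\begin{lemma}\label{lem-origin}
After a translation of the coordinate $u$, there is a polynomial $\ell$ of degree at most $g+1$ such that $\ell(0)^2=p(0)\neq0$ and
\begin{equation}\label{e-R}
R(u,\tilde u)=\ell(u)\ell(\tilde u)+\sum_{j,k=1}^{g+1}r_{jk}\,u^j\tilde u^k,\qquad r_{11}=0 .
\end{equation}
\end{lemma}

\begin{proof}
Consider the polynomial
$$D(a)=\left(R\,R_{u\tilde u}-R_uR_{\tilde u}\right)(a,a).$$
Since $R(u,u)=p(u)$ is monic of degree $2g+1$, the monomial $(u\tilde u)^{g+1}$ does not occur in $R$, and the homogeneous part of $R$ of highest degree is $\frac12(u\tilde u)^g(u+\tilde u)$. So the leading term of $D$ is
$$\left(g(g+1)-\frac{(2g+1)^2}4\right)a^{4g}=-\frac14a^{4g}.$$
As $g\geq1$, the polynomial $D$ has a root $a$. We have $R_u(a,a)=R_{\tilde u}(a,a)=\frac12p'(a)$. If $p(a)$ were zero, then $D(a)=-\frac14p'(a)^2$ would be nonzero, because the roots of $p$ are simple. Hence $p(a)\neq0$.

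Translate $u$ so that $a=0$. This preserves the form of \eqref{e-klein}. Choose a square root of $p(0)$ and set $\ell(u)=R(u,0)/\sqrt{p(0)}$. Then $R(u,\tilde u)-\ell(u)\ell(\tilde u)$ vanishes when $u=0$ and when $\tilde u=0$. The coefficient of $u\tilde u$ in it is $D(0)/p(0)=0$.
\end{proof}

With this choice of $u$ we define
\begin{equation}\label{e-data}
\psi=s+i\ell(u),\qquad \eta=p'(u)\,du=2s\,ds .
\end{equation}

\begin{proposition}\label{prop-admissible}
The triple $(u,\psi,\eta)$ is admissible. The forms $\eta,u\eta,u^2\eta,\psi\eta$ are exact on $\Sigma$ and linearly independent over $\C$.
\end{proposition}

\begin{proof}
We have $s\tilde s+\ell\tilde\ell=\psi\tilde\psi-i\psi\tilde\ell-i\ell\tilde\psi$. Combining this with \eqref{e-q-family}, \eqref{e-klein} and \eqref{e-R}, we get
\begin{equation}\label{e-Lq}
Lq=-\frac14\Big(\psi\tilde\psi-i\psi\tilde\ell-i\ell\tilde\psi+\sum_{j,k=1}^{g+1}r_{jk}\,u^j\tilde u^k\Big)\,\eta\theta\,\tilde\eta\tilde\theta .
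\end{equation}
By \eqref{e-W} and the description of $\mathcal K$,
\begin{gather*}
\eta\theta\in W_{-1},\qquad u\eta\theta\in W_0,\qquad \psi\eta\theta\in W_2,\\
u^j\eta\theta\in W_1\quad\text{for }2\leq j\leq g+1 .
\end{gather*}
In each of the first three terms of \eqref{e-Lq}, one factor lies in $W_2$ and the other lies in $W_{-1}+W_0+W_1+W_2$. Since $r_{11}=0$, each remaining term has one factor in $W_1$ and the other in $W_0$ or $W_1$. So the triple is admissible.

The forms $u^j\eta$ and $\ell\eta$ are differentials of polynomials in $u$, and $s\eta=d(\frac23s^3)$. This proves exactness. Independence holds because $1,u,u^2$ are independent and $s$ is not a function of $u$.
\end{proof}

At the two zeros of $u$ we have $\psi=(\pm1+i)\ell(0)\neq0$. So Proposition \ref{prop-angle} applies, and the K\"ahler angle of $X_\lambda$ is $O(\lambda^{-1})$ everywhere and tends to zero along the end.

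\begin{proof}[Proof of Theorem \ref{maintheorem}]
We begin with $n=5$. By Proposition \ref{prop-admissible}, $X_\lambda:\Sigma\to\R^5$ is well defined for every $\lambda$. By Theorem \ref{thm-key}, we can fix $\lambda$ so large that $X=X_\lambda$ is stable and not holomorphic. The function $F=x_4+ix_5$ is a nonconstant polynomial in $u$ and $s$, so it has a pole at $\infty$. Hence $X$ is proper and complete, and it has finite total curvature.

A map of the form \eqref{e-weier} is full exactly when its components $\Phi_k$ are linearly independent over $\R$. In our case $\Phi_1,\dots,\Phi_4$ are independent over $\C$, and $\Phi_5=-i\Phi_4$. So $X$ is full.

\vspace{.1in}

\noindent{\bf Claim:} {\it For almost every $c\in\C$, the map $(X,s+cu):\Sigma\to\R^5\times\C$ is an embedding.}

\vspace{.1in}

This map is proper. The forms $ds$ and $du$ have no common zero on $\Sigma$. So each of the finitely many branch points of $X$ is a zero of $ds+c\,du$ for at most one $c$, and for all other $c$ the map is an immersion. It remains to prove injectivity. Let
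$$\Delta=\{(z,w)\in\Sigma\times\Sigma\ |\ z\neq w,\ X(z)=X(w)\}.$$
This set is contained in the algebraic curve $\mathcal C=\{z\neq w,\ F(z)=F(w)\}$. Outside a finite set, $\mathcal C$ is locally the graph of a biholomorphic map $w=w(z)$ between open subsets of $\Sigma^\circ$.

Suppose that the harmonic function $X(z)-X(w(z))$ vanishes on an open set. Then $\phi(z)$ and $\phi(w(z))$ are proportional there. By \eqref{e-family}, so are the values of $(1,u,u^2,\psi)$ at the two points. Thus $u$ and $\psi$, and hence also $s$, take the same values at $z$ and $w(z)$. This contradicts $z\neq w(z)$. By real analyticity, $\Delta$ therefore has area zero in $\mathcal C$.

If $s+cu$ takes the same value at the two points of a pair $(z,w)\in\Delta$, then $u(z)\neq u(w)$ and
$$c=-\frac{s(z)-s(w)}{u(z)-u(w)} .$$
The right hand side is holomorphic on the part of $\mathcal C$ where $u(z)\neq u(w)$. So it maps sets of area zero to sets of area zero in $\C$. The claim follows.

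\vspace{.1in}

Now let $n=5+2m$ with $m\geq1$. Take $H_1=s+cu$ with $c$ as in the claim. At the points where $s=0$, all the $\Phi_k$ vanish and $dH_1$ does not. So $\Phi_1,\dots,\Phi_4,dH_1$ are independent over $\C$. Choose for $H_2,\dots,H_m$ distinct high powers of $u$, so that $\Phi_1,\dots,\Phi_4,dH_1,\dots,dH_m$ are still independent. Then $(X,H_1,\dots,H_m)$ is a full proper embedding into $\R^n$ with finite total curvature. It is stable and not holomorphic by Corollary \ref{cor-enlarge}(b).

Finally, let $n\geq6$ be even. We apply Corollary \ref{cor-enlarge}(a) to the component $\Phi_3$ of the example in $\R^{n-1}$. The period condition holds because $\Phi_3$ is exact, and the new components are independent over $\R$. The old map is the composition of the new one with a linear map. So the new map is proper, and it is an embedding if the old one is.
\end{proof}

Every once punctured torus is of the form $s^2=p(u)$ with $p$ a cubic, so Corollary \ref{cor-genus-one} follows.

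\begin{proof}[Proof of Corollary \ref{cor-table}]
For $g\geq1$ and $n\geq5$ we apply Theorem \ref{maintheorem}. For $n\leq4$ we regard the surface as a stable surface in $\R^4$. It is parabolic, and an oriented parabolic stable branched minimal surface in $\R^4$ is holomorphic by \cite{Mi1,Mi2}. The case $g=0$ is also known (\cite{Mi1,ST}), and it can be read off from Proposition \ref{prop-criterion}. Indeed, here $N\equiv0$, so $M\equiv0$. Polarization gives $Lq\equiv0$, and hence $q\equiv0$.
\end{proof}

\begin{remark}\label{rmk-explicit}
On the hexagonal torus $s^2=u^3+1$ everything is explicit. Applying \eqref{e-L-inv} to $u\mapsto e^{2\pi i/3}u$ shows that $R$ contains only monomials of total degree $0$ or $3$. Hence $R=1+\frac12u\tilde u(u+\tilde u)$, and we may take $\ell=1$. Up to a translation,
$$2X_\lambda=\left(\frac{3\lambda}5u^5-\frac1\lambda\bar u^3,\ \ \frac32\re u^4,\ \ \lambda^2\Big(\frac23s^3+iu^3\Big)\right)\in\C\times\R\times\C .$$
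Let $m_0,m_1,m_2,m_3$ be the pairings of $\mu$ with $\eta\theta$, $u\eta\theta$, $u^2\eta\theta$, $\psi\eta\theta$. Then \eqref{e-Lq} and \eqref{e-N-family} become
\begin{align*}
M&=-\tfrac14\left(m_3^2-2im_0m_3+m_1m_2\right),\\
\|\theta\|^2N_\lambda^2&=\tfrac12\lambda^{-2}|m_0|^2+|m_1|^2+\tfrac12\lambda^2|m_2|^2+\tfrac12\lambda^4|m_3|^2 .
\end{align*}
So $|M|\leq\frac12(\lambda^{-1}+\lambda^{-4})\|\theta\|^2N_\lambda^2$. Since
$$\|\theta\|^2=2\int_{\C}\frac{dx\,dy}{|z^3+1|}=\frac{2\pi}3\,\frac{\Gamma(1/3)\,\Gamma(1/6)}{\Gamma(2/3)\,\Gamma(5/6)}<21,$$
this surface is stable for every $\lambda\geq4$.
\end{remark}

\vspace{.2in}

\section{Examples in flat tori}

In this section we apply Theorem \ref{thm-key} to a closed surface. Let $\Sigma=\Sb$ be the compact Riemann surface of the equation
\begin{equation}\label{e-trigonal}
\psi^3=1-u^6,
\end{equation}
and let $\eta=du/\psi^2$. Minimal immersions of trigonal curves into flat tori of dimensions three and four were studied by Shoda (\cite{Sh}).

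The map $u$ has degree three and is totally ramified over the six roots of $1-u^6$. So $g=4$. At each of the three points over $u=\infty$, the function $u$ has a simple pole, $\psi$ has a double pole, and $\eta$ has a double zero. The form $\eta$ has no other zeros and no poles. It follows that
\begin{equation}\label{e-basis}
\eta,\quad u\eta,\quad u^2\eta,\quad\psi\eta
\end{equation}
is a basis of $\mathcal K$, and that $\eta$ and $u^2\eta$ have no common zero. Put $\zeta=e^{2\pi i/3}$.

\begin{lemma}\label{lem-trigonal}
The triple $(u,\psi,\eta)$ is admissible.
\end{lemma}

\begin{proof}
For $a=0,1,2$, let $E_a$ be the space of quadratic differentials $\psi^ar(u)\eta^2$, where $r$ is a polynomial of degree at most $4-2a$. These are holomorphic, and the dimensions of the three spaces are $5$, $3$ and $1$.

The automorphism $\sigma(u,\psi)=(u,\zeta\psi)$ satisfies $\sigma^*\eta=\zeta\eta$, so it acts on $E_a$ by $\zeta^{a+2}$. Hence the sum $E_0+E_1+E_2$ is direct. Its dimension is $9=3g-3$, so it is the space of all holomorphic quadratic differentials. As $Lq$ is holomorphic on $\Sb\times\Sb$, we obtain
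$$Lq\in\bigoplus_{a,b}E_a\otimes E_b .$$
By \eqref{e-L-inv} and \eqref{e-q-family}, $\sigma\times\sigma$ multiplies $Lq$ by $\zeta^2$. It acts on $E_0\otimes E_0$ by $\zeta^4\neq\zeta^2$. So $Lq$ has no component in $E_0\otimes E_0$. Since $E_0\subset W_{-1}+W_1$ and $E_1,E_2\subset W_2$, every other component has a factor in $W_2$ and is of the required form.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-tori}]
We first determine the periods. Consider the arcs
$$\gamma_{jk}(t)=\left(e^{j\pi i/3}t,\ \zeta^k(1-t^6)^{1/3}\right),\qquad 0\leq t\leq1,$$
for $0\leq j\leq5$ and $0\leq k\leq2$. Their union is the preimage under $u$ of a star with six edges. The complement of the star in the Riemann sphere is a disk containing no branch value. So the arcs form the $1$-skeleton of a cell decomposition of $\Sigma$, and every cycle is homologous to an integer combination of them.

The integrals of the four forms \eqref{e-basis} over $\gamma_{00}$ are the positive numbers
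$$b_m=\int_0^1\frac{t^m\,dt}{(1-t^6)^{2/3}}\quad(m=0,1,2),\qquad b_3=\int_0^1\frac{dt}{(1-t^6)^{1/3}} .$$
The integrals over $\gamma_{jk}$ are these numbers multiplied by sixth roots of unity. Hence the periods of the four forms lie in $b_0\Z[\zeta],\dots,b_3\Z[\zeta]$, respectively.

Choose $\lambda^2=d\,b_0/b_2$, where $d$ is a positive integer. Then $\lambda b_2=d\,\lambda^{-1}b_0$. By \eqref{e-family}, the periods of $\Phi^\lambda_k$ lie in $c_k\Z[\zeta]$, where
$$c_1=\frac{b_0}{2\lambda},\qquad c_2=ic_1,\qquad c_3=b_1,\qquad c_4=\frac{\lambda^2b_3}2,\qquad c_5=ic_4 .$$
The real parts of the elements of $\Z[\zeta]$ lie in $\frac12\Z$, and their imaginary parts lie in $\frac{\sqrt3}2\Z$. Each $c_k$ is real or purely imaginary. So the real periods of $\Phi_k^\lambda$ lie in a cyclic subgroup of $\R$, and the same holds for $\sqrt2\,\Phi^\lambda_k$ and for $i\Phi^\lambda_k$.

It follows that $X_\lambda$ is a well defined map from $\Sigma$ to a rectangular torus $\R^5/\Gamma$. It has no branch points, because $\eta$ and $u^2\eta$ have no common zero. It is full, because the forms \eqref{e-basis} are independent. By Lemma \ref{lem-trigonal} and Theorem \ref{thm-key}, it is stable and not holomorphic when $d$ is large.

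For $n=6,7,8$ we apply Corollary \ref{cor-enlarge}(a) to one, two or three of the components $\Phi^\lambda_1,\Phi^\lambda_2,\Phi^\lambda_3$. The real periods again lie in a rectangular lattice, and the components remain independent over $\R$.
\end{proof}

By \eqref{e-trigonal}, $u$ and $\psi$ have no common zero. So Proposition \ref{prop-angle} shows that, for any $\varepsilon>0$, the five dimensional example can be chosen with $\cos\alpha\geq1-\varepsilon$ everywhere.

\begin{remark}\label{rmk-genus}
There is no closed example of genus $g\leq3$ in a flat torus of any dimension. Micallef proved that a stable conformal minimal immersion of a hyperelliptic Riemann surface into a flat torus is holomorphic (\cite{Mi3}). In genus zero there is no nonconstant harmonic map. In the remaining cases, $g=1$ or the surface is a smooth plane quartic, and the holomorphic $1$-forms satisfy no quadratic relation. Then $\Phi\cdot\Phi=0$ forces $q\equiv0$, and Lemma \ref{lem-hol} applies.
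\end{remark}

\vspace{.2in}

{\small
\begin{thebibliography}{99}

\bibitem{AM} C. Arezzo and M. J. Micallef, {\em Minimal surfaces in flat tori}, Geom. Funct. Anal., {\bf 10} (2000), 679-701.

\bibitem{AMP} C. Arezzo, M. J. Micallef and G. P. Pirola, {\em Stable minimal surfaces of finite total curvature}, Comm. Anal. Geom., {\bf 10} (2002), 11-22.

\bibitem{Ba} H. F. Baker, {\em Abel's theorem and the allied theory, including the theory of the theta functions}, Cambridge University Press, 1897.

\bibitem{CO} S. S. Chern and R. Osserman, {\em Complete minimal surfaces in Euclidean $n$-space}, J. Analyse Math., {\bf 19} (1967), 15-34.

\bibitem{CW} S. S. Chern and J. Wolfson, {\em Minimal surfaces by moving frames}, Amer. J. Math., {\bf 105} (1983), 59-83.

\bibitem{CFG} E. Colombo, P. Frediani and A. Ghigi, {\em On totally geodesic submanifolds in the Jacobian locus}, Internat. J. Math., {\bf 26} (2015), 1550005.

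\bibitem{dCP} M. do Carmo and C. K. Peng, {\em Stable complete minimal surfaces in $\R^3$ are planes}, Bull. Amer. Math. Soc. (N.S.), {\bf 1} (1979), 903-906.

\bibitem{EM} N. Ejiri and M. J. Micallef, {\em Comparison between second variation of area and second variation of energy of a minimal surface}, Adv. Calc. Var., {\bf 1} (2008), 223-239.

\bibitem{FCS} D. Fischer-Colbrie and R. Schoen, {\em The structure of complete stable minimal surfaces in $3$-manifolds of nonnegative scalar curvature}, Comm. Pure Appl. Math., {\bf 33} (1980), 199-211.

\bibitem{FS} A. Fraser and R. Schoen, {\em Stability and largeness properties of minimal surfaces in higher codimension}, arXiv:2303.07423.

\bibitem{HLSZ} X. Han, J. Li, J. Sun and J. Zhou, {\em A Bernstein type theorem for a two dimensional translating soliton in $\R^4$ with finite total curvature}, arXiv:2608.30570.

\bibitem{LW} C. Li and Y. Wang, {\em Holomorphicity and sharp systolic estimates for stable minimal surfaces}, arXiv:2611.41897.

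\bibitem{LR} F. J. L\'opez and A. Ros, {\em On embedded complete minimal surfaces of genus zero}, J. Differential Geom., {\bf 33} (1991), 293-300.

\bibitem{MS} V. Markovi\'c and N. Sagman, {\em Minimal surfaces and the new main inequality}, Ann. Fenn. Math., {\bf 49} (2024), 99-117.

\bibitem{Mi1} M. J. Micallef, {\em Stable minimal surfaces in Euclidean space}, J. Differential Geom., {\bf 19} (1984), 57-84.

\bibitem{Mi2} M. J. Micallef, {\em A note on branched stable two-dimensional minimal surfaces}, Proc. Centre Math. Anal. Austral. Nat. Univ., vol. 10, 157-162.

\bibitem{Mi3} M. J. Micallef, {\em Stable minimal surfaces in flat tori}, Contemp. Math., {\bf 49} (1986), 73-78.

\bibitem{Po} A. V. Pogorelov, {\em On the stability of minimal surfaces}, Soviet Math. Dokl., {\bf 24} (1981), 274-276.

\bibitem{ST} N. Sagman and T.-R. Thalmaier, {\em Holomorphicity of stable minimal surfaces of low genus}, arXiv:2605.04399.

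\bibitem{SS} M. Schiffer and D. C. Spencer, {\em Functionals of finite Riemann surfaces}, Princeton University Press, 1954.

\bibitem{Sh} T. Shoda, {\em Trigonal minimal surfaces in flat tori}, Pacific J. Math., {\bf 232} (2007), 401-422.

\end{thebibliography}}

\end{document}
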